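# Irreducibility of associated varieties of vertex algebras

Claude

*Autonomous unpublished manuscript*

**Contents.**

1. Introduction.

   Notation.
2. Lines on symplectic cones.
3. Untwisting a vertex algebra.
4. The irreducibility theorem.
5. Open problems.

## 1. Introduction.

The aim of this paper is to prove the affine analogue of Joseph's theorem [J] on primitive ideals: if the associated variety of a simple affine vertex algebra lies in the nilpotent cone, then it is the closure of a single orbit. This was conjectured by Arakawa and Moreau. We prove the corresponding statement for simple W-algebras at all noncritical levels, and deduce both from a theorem about general vertex algebras.

The associated variety $X$ of a vertex algebra $V$ is the reduced spectrum of Zhu's Poisson algebra $V/C_2(V)$ ([Z], [A12]). If $X$ has finitely many symplectic leaves then $V$ is called quasi-lisse [A-K]. The general conjecture of Arakawa and Moreau ([A-M17], [A-M18b]) concerns simple, positively graded, finitely strongly generated conformal vertex algebras, and says that $X$ is irreducible if $V$ is quasi-lisse.

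Our main result, theorem 4.3, proves this under two extra assumptions: $V$ is self-dual, and the symplectic form on each component of $X$ extends to a resolution of singularities. Both hold for quasi-lisse simple affine vertex algebras and W-algebras, so for these the conjecture is settled. We have not been able to remove the assumptions in general.

The picture of untwisting in section 3 comes from Borcherds' construction [B99]. He starts with the commutative ring of functions on a space of maps from a line to a variety, and turns it into a vertex algebra by twisting the product with a singular bicharacter. The bicharacter becomes the two point function. We go in the opposite direction. A general vertex algebra has no coproduct, so it is not literally a twist, but both ingredients leave a trace. Up to commutators, its modes multiply like coordinates on a space of maps from a line to $X$. If it is self-dual, its two point function can be inverted, and this gives a nonzero formal function on $X\times X$ that resembles the bicharacter. We show that the existence of this function forces two general points of $X$ to lie on a rational curve, so they lie in the same component.

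Section 2 contains the geometry. Its main point is that a line through a general point of a symplectic cone is orthogonal to the Euler vector field. Section 3 constructs the formal function and compares products of modes with commutative products. Section 4 combines these into two systems of differential equations. The first comes from lines, and gives an upper bound for the Taylor coefficients of the function. The second exists if two general points cannot be joined by a conic, and has no nonzero solution satisfying this bound. Section 5 lists what remains open.

The earlier cases of the conjecture known to us were proved by finding $X$ explicitly. They include admissible levels [A15], levels related to the Deligne series [A-M18a], and the corresponding W-algebras [A-M18b]. Shan, Yan and Zhao [S-Y-Z] conjecture a formula for $X$ at many other levels. Our proof gives no formula for $X$. Ginzburg [Gi] extended Joseph's theorem to associative algebras with finitely many symplectic leaves, by a different method.

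Several of our tools have well known antecedents. The vector in lemma 3.2 is an irregular vector of the kind used by Gaiotto [Ga], and the filtration in section 3 is a two point variant of Li's [L05]. Lemma 2.3 is a singular version of the fact that lines on a contact manifold are tangent to the contact distribution; see [Ke]. The comparison of growth rates in section 4 is modeled on the theory of slopes of $D$-modules [La].

### Notation.

- $a^i$, $\Delta_i$: Generators and their weights.
- $A$: A bigraded polynomial ring; see definition 3.4.
- $C$: A constant independent of $h$, which may change from line to line.
- $E$: The Euler vector field.
- $\eta$: A fixed point of $X$.
- $h$: A weight, in $\frac12\mathbf Z$.
- $H_i$: The Hamiltonian vector field $\{a^i,\cdot\}$.
- $N(p,q)$: A space of formal functions; see definition 3.4.
- $O(Y)_h$: The regular functions of weight $h$ on $Y$.
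- $\omega$: A symplectic form.
- $U$: An affine open cone in $Y$.
- $V$, $X$: A vertex algebra over $\mathbf C$ and its associated variety.
- $w$: The vector attached to $\eta$ in lemma 3.2.
- $Y$: An irreducible cone, usually a component of $X$.
- $Z$: A linear map from $A$ to formal functions on $U$.

## 2. Lines on symplectic cones.

**Definition 2.1.** *A cone is a reduced complex affine variety $Y$ whose coordinate ring is graded by $\frac12\mathbf Z_{\ge0}$, with $O(Y)_0=\mathbf C$. A symplectic cone is an irreducible cone of positive dimension with a generically nondegenerate Poisson bracket of weight $-1$, whose symplectic form $\omega$ extends to a regular 2-form on some resolution of $Y$.*

The last condition is the one in Beauville's definition of symplectic singularities [Be], but we do not ask $Y$ to be normal.

We let $c\in\mathbf C^*$ act on a cone so that $\phi(c\cdot x)=c^{2h}\phi(x)$ for $\phi\in O(Y)_h$. This multiplies $\omega$ by $c^2$. The Euler field is given by $E\phi=h\phi$. An open cone is a nonempty Zariski open subset stable under $\mathbf C^*$. Fix homogeneous generators $a^1,\ldots,a^r$ of $O(Y)$, of weights $\Delta_i>0$.

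**Definition 2.2.** *A morphism $\gamma:\mathbf A^1\to Y$ is a line if $\deg a^i(\gamma(t))\le\Delta_i$ for all $i$, and a conic if $\deg a^i(\gamma(t))\le2\Delta_i$ for all $i$. The end of a conic is the point $\lim_{t\to\infty}t^{-1}\cdot\gamma(t)$ of $Y$, whose coordinates are the coefficients of $t^{2\Delta_i}$.*

**Lemma 2.3.** *A symplectic cone $Y$ contains an open cone, smooth and symplectic, such that every line $\gamma$ with $\gamma(0)$ in this open cone has the following properties.*

1. *$\omega(E,\gamma'(0))=0$.*
2. *If $\gamma'(0)=0$ then $\gamma$ is constant.*
3. *If $\deg a^i(\gamma(t))<\Delta_i$ for all $i$ then $\gamma$ is constant.*

Proof. Each statement concerns an affine variety of lines that is stable under $\mathbf C^*$: all lines, the lines with $\gamma'(0)=0$, or the lines satisfying the strict inequalities. Some irreducible components of these varieties may fail to dominate $Y$ under $\gamma\mapsto\gamma(0)$. We remove the closures of their images from the open symplectic leaf. By continuity it remains to prove each statement on the smooth locus $S$ of a dominant component.

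In cases 1 and 2 put $m=1$, $n=2$. In case 3 choose positive integers with $n>2m$ and $n\deg a^i(\gamma(t))\le 2m\Delta_i$ for all $i$ and all $\gamma\in S$. In every case
$$\Gamma(\gamma,c,t)=c^m\cdot\gamma(t/c^n)$$
is polynomial in $c$ and $t$, so it defines a dominant morphism $\Gamma:S\times\mathbf A^2\to Y$. A resolution of $Y$ is proper over $Y$, so $\Gamma$ lifts to it outside a subset of codimension at least 2. Therefore $\Gamma^*\omega$ is regular on all of $S\times\mathbf A^2$.

Let $\alpha$ be the contraction of $\Gamma^*\omega$ with $\partial_t$. If $c$ has degree 1 and $t$ has degree $n$, then $\alpha$ is a regular 1-form of degree $2m-n$. In case 3 this degree is negative, so $\alpha=0$. In cases 1 and 2 it is zero, so $\alpha$ is pulled back from $S$.

At $c=1$, $t=0$ we have $\partial_t\Gamma=\gamma'(0)$, and in cases 1 and 2 we have $\partial_c\Gamma=2E$. Statement 1 follows because $\alpha$ has no $dc$ term. In case 2 the form $\alpha$ vanishes at $c=1$, $t=0$, so again $\alpha=0$.

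Finally, if $\alpha=0$ then $\partial_t\Gamma=0$, because $\Gamma$ is generically a submersion and $\omega$ is generically nondegenerate. So the lines are constant in cases 2 and 3. This proves lemma 2.3.

We also need norms for which differentiating a function of weight $h$ costs a factor of about $h$, even when the differential operator has poles. An operator has weight $\kappa$ if it raises weights by $\kappa$.

**Lemma 2.4.** *Let $Y$ be an irreducible cone of positive dimension. Any open cone in $Y$ contains a smooth affine open cone $U$ for which there are norms $\|\cdot\|$ on the spaces $O(Y)_h$ with the following property. Given finitely many differential operators $D_j$ on $U$, of order at most $\sigma_j$ and of weight $\kappa_j$, there is a constant $C$ such that*
$$\|\phi\|\le C\sum_j(1+h)^{\sigma_j+2\kappa_j}\|\phi_j\|$$
*whenever $\phi\in O(Y)_h$, $\phi_j\in O(Y)_{h-\kappa_j}$ and $\phi=\sum_jD_j\phi_j$.*

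Proof. Choose a homogeneous Noether normalization $\mathbf C[y_1,\ldots,y_d]\subset O(Y)$. Choose a nonzero homogeneous $f\in\mathbf C[y]$ such that $U=\{f\ne0\}$ is smooth and lies in the given open cone. Let $K$ be the compact subset of $Y$ where all $|y_i|\le1$, and put
$$\|\phi\|_0=\max_K|f^{2h}\phi|,\qquad \|\phi\|=(2h)!\,\|\phi\|_0 .$$

We first show that the maximum is attained at a point $x$ with $|f(x)|\ge\epsilon$, where $\epsilon>0$ is independent of $h$ and $\phi$. We may assume that $h>0$ and $\phi\neq0$.

Let $s_1,s_2,\ldots\in\mathbf C[y]$ be the coefficients of the characteristic polynomial of $\phi$ over $\mathbf C(y)$. Their number is fixed and their degrees are at most $Ch$. The values of $\phi$ over a point $y$ are roots of this polynomial, and for general $y$ they are all the roots. The largest absolute value of a root is within a constant factor of $\max_j|s_j(y)|^{1/j}$.

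Gelfond's inequality [B-G, section 1.6] says that polynomials on the unit polydisc satisfy
$$\max|F|\,\max|G|\le C^{\deg F+\deg G}\max|FG|.$$
Applying it to $f^{2hj}$ and $s_j$ gives $\|\phi\|_0\ge C^{-h}\max_K|\phi|$. So $|f(x)|^{2h}\ge C^{-h}$ at a maximum point $x$, as claimed.

These points $x$ lie in a fixed compact subset of $U$, which we cover by finitely many coordinate charts. Take a coordinate polydisc about $x$ whose radius is a small fixed multiple of $1/(1+h)$. On it $|f|^{2(h-\kappa_j)}$ is within a constant factor of $|f(x)|^{2h}$. The polydisc lies in $c\cdot K$ for some $c$ with $1\le c\le1+C/(1+h)$, so homogeneity gives $|f^{2(h-\kappa_j)}\phi_j|\le C\|\phi_j\|_0$ on it. Cauchy's estimates now give
$$\|\phi\|_0\le|f(x)|^{2h}\sum_j|D_j\phi_j(x)|\le C\sum_j(1+h)^{\sigma_j}\|\phi_j\|_0 .$$
As $(2h)!\le C(1+h)^{2\kappa_j}(2h-2\kappa_j)!$ whenever $h\ge\kappa_j$, this proves lemma 2.4.

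## 3. Untwisting a vertex algebra.

For the rest of the paper $V=\bigoplus V_h$ is a conformal vertex algebra graded by $\frac12\mathbf Z_{\ge0}$, with $V_0=\mathbf C1$. We assume that it is strongly generated by finitely many homogeneous elements $a^1,\ldots,a^r$ of weights $\Delta_i\ge1$. Half integral weights are allowed so as to include W-algebras. For homogeneous $b$ we write $b_n=b_{(n+\operatorname{wt}b-1)}$, so $b_n$ lowers weights by $n$.

The space $C_2(V)$ is spanned by the elements $b_{(-2)}c$, and contains $b_{(-n)}c$ for all $n\ge2$. The quotient $V/C_2(V)$ is a Poisson algebra generated by the $a^i$, with product $b_{(-1)}c$ and bracket $b_{(0)}c$. Its reduced spectrum $X$ is a cone, and the irreducible components of $X$ are Poisson subvarieties. We write $b(\eta)$ for the value of the image of $b$ at $\eta\in X$.

**Definition 3.1.** *We call $V$ self-dual if it has a nondegenerate bilinear form, with distinct weight spaces orthogonal, such that*
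$$(b_nv,v')=e^{\pi i\operatorname{wt}b}\sum_{j\ge0}\frac1{j!}\big(v,(L_1^jb)_{-n}v'\big).$$

Self-duality is used only in the next lemma. Note that every mode acts on the completion $\prod_hV_h$.

**Lemma 3.2.** *Suppose $V$ is self-dual and $\eta\in X$. There is a vector $w\in\prod_hV_h$ with nonzero component in $V_0$ such that, for all homogeneous $b$,*
$$b_nw=0\quad(n>\operatorname{wt}b),\qquad b_{\operatorname{wt}b}\,w=b(\eta)w .$$

Proof. The weight spaces are finite dimensional, so we can define $w$ by $(w,v)=e^{-\pi i\operatorname{wt}v}v(\eta)$ for homogeneous $v$. If $n\ge\operatorname{wt}b$ then $(L_1^jb)_{-n}v$ lies in $C_2(V)$, except when $j=0$ and $n=\operatorname{wt}b$. In that case it is $b_{(-1)}v$, whose value at $\eta$ is $b(\eta)v(\eta)$. Substituting into definition 3.1 proves lemma 3.2.

**Example 3.3.** For the Heisenberg algebra with $[a_m,a_n]=m\delta_{m+n,0}$ we have $w=\exp(\eta a_{-1})1$. Its image as a formal function of $\xi\in X=\mathbf A^1$ is $e^{\xi\eta}$, a bicharacter of the additive group. For the even part of the $\beta\gamma$ system we have $X=\mathbf C^2/\pm1$, and after rescaling the function is $\cosh\omega(\xi,\eta)$. The coefficients decrease like $1/h!$ in the first case and like $1/(2h)!$ in the second. Lemma 4.2 will show that the faster decrease always holds for symplectic cones.

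Now fix $\eta$ and $w$ as in lemma 3.2, a component $Y$ of $X$, and an affine open cone $U\subset Y$. Let $\pi$ be the natural map from $\prod V_h$ to $\prod O(Y)_h$. Then
$$\pi(a^i_nv)=0\quad(n<-\Delta_i),\qquad\pi(a^i_{-\Delta_i}v)=a^i\pi(v),\qquad\pi(a^i_{1-\Delta_i}v)=H_i\pi(v).$$
By a formal function on $U$ we mean a sum $\sum\phi_h$ with $\phi_h\in O(U)_h$ and $h$ bounded below. Differential operators on $U$ act on formal functions.

**Definition 3.4.** *Let $A$ be the commutative polynomial ring over $O(U)$ in variables $x_{i,n}$, for $n\in\Delta_i+\mathbf Z$ and $|n|<\Delta_i$. We extend the notation by*
$$x_{i,-\Delta_i}=a^i\in O(U),\qquad x_{i,\Delta_i}=a^i(\eta)\in\mathbf C,\qquad x_{i,n}=0\quad(|n|>\Delta_i).$$
*We give $O(U)_h$ the bidegree $(2h,h)$, and $x_{i,n}$ the bidegree $(\Delta_i-n,\max(-n,0))$.*

*For a monomial $u$ in the variables, let $W_u$ be the product of the corresponding modes $a^i_n$, in a fixed order in which $n$ is nondecreasing from left to right. Put $Z(u)=\pi(W_uw)$, and extend $Z$ to $A$ by $O(U)$-linearity. We let $N(p,q)$ be the span of the formal functions $Z(u)$, for $u\in A$ of bidegree $(p',q')$ with $p'\le p$ and $q'\ge q$.*

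For an element of bidegree $(p,q)$ the number $p-2q$ is a nonnegative integer. It is zero on $O(U)$, and it is $\Delta_i-|n|>0$ for a variable $x_{i,n}$.

A word is a formal product $W=b^1_{n_1}\cdots b^m_{n_m}$ of modes of homogeneous elements of $V$. We put
$$p(W)=\sum_j(\operatorname{wt}b^j-n_j),\qquad q(W)=\max_{0\le j\le m}\big(-n_1-\cdots-n_j\big).$$
If all the $b^j$ are among the generators $a^i$, we write $\overline W\in A$ for the product of the corresponding $x_{i,n}$. The next lemma says that to leading order the product of modes is the commutative product of $A$.

**Lemma 3.5.** *Let $W$ be a word, and put $p=p(W)$, $q=q(W)$.*

1. *$\pi(Ww)\in N(p,q)$.*
2. *If $W$ is a word in the generators then $\pi(Ww)-Z(\overline W)\in N(p-1,q)$.*

Proof. The commutator $[b_m,c_n]$ is a finite linear combination of the modes $(b_{(j)}c)_{m+n}$ with $j\ge0$. So replacing two adjacent letters by their commutator shortens a word and lowers $p$ by at least 1.

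If $p<0$ then some letter $b_n$ has $n>\operatorname{wt}b$. Moving it to the right end and using induction on the length shows that $Ww=0$. For a word in the generators we also have $\overline W=0$. So both statements hold for $p<0$, and we use induction on the integer $p$.

We prove statement 2 first. Suppose $W$ contains adjacent letters $b_mc_n$ with $m>0\ge n$. The maximum defining $q$ is not attained between them, so exchanging them or replacing them by their commutator does not decrease $q$. The commutator terms therefore contribute elements of $N(p-1,q)$, by induction. So we may assume that the letters with $n\le0$ all come before those with $n>0$.

The maximum is now attained between these two blocks, so we may also permute the letters within each block. Move the letters with $n\le-\Delta_i$ to the far left and those with $n\ge\Delta_i$ to the far right, and put the others in the order of definition 3.4. By lemma 3.2 and the formulas for $\pi$, the resulting word gives $Z(\overline W)$.

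For statement 1, write each $b^j$ as a linear combination of elements $a^{i_1}_{(-1)}\cdots a^{i_s}_{(-1)}1$ and $b_{(-2)}c$ of the same weight. Expand their modes using
$$(b_{(-1)}c)_n=\sum_j{:}b_jc_{n-j}{:},\qquad (b_{(-2)}c)_n=-\sum_j(j+\operatorname{wt}b)\,{:}b_jc_{n-j}{:}.\tag{$*$}$$
Here ${:}b_jc_l{:}$ is $b_jc_l$ if $j\le-\operatorname{wt}b$, and is $c_lb_j$ otherwise. Only finitely many terms survive on applying the word to $w$, because for large $|j|$ it has a final segment with $p<0$.

Neither substitution decreases $q$. The first preserves $p$, and the second lowers it by 1. So we are left with words in the generators, which are covered by statement 2, and words with smaller $p$, which are covered by induction. For the former, note that $\overline W$ has bidegree $(p(W),q')$ with $q'\ge q(W)$. This proves lemma 3.5.

A relation is a weighted homogeneous polynomial $F$ such that $F(a^1,\ldots,a^r)=0$ in $V/C_2(V)$. The common zero set of the relations is $X$. Define $F_n\in A$ by
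$$F(x_1(t),\ldots,x_r(t))=\sum_nF_n\,t^{n+\operatorname{wt}F},\qquad x_i(t)=\sum_nx_{i,n}\,t^{n+\Delta_i}.$$
The common zeros of all the $F_n$ are the conics in $X$ that start in $U$ and end at $\eta$.

**Lemma 3.6.** *If $u\in A$ has bidegree $(p,q)$ and $F$ is a relation, then*

1. *$H_iZ(u)-Z(x_{i,1-\Delta_i}u)\in N(p+2\Delta_i-2,\ q+\Delta_i-1)$;*
2. *$Z(uF_n)\in N(p+\operatorname{wt}F-n-1,\ q+\max(-n,0))$.*

Proof. If $u$ is a monomial in the variables, statement 1 is lemma 3.5 for the word $a^i_{1-\Delta_i}W_u$. Multiplying $u$ by a homogeneous $\phi\in O(U)$ introduces one extra term $\{a^i,\phi\}Z(u)$, which lies in the required space.

In statement 2 we may assume that $u$ is a monomial. Write $W_u=W_-W_+$, where $W_-$ consists of the letters with nonpositive index. Let $b\in V$ be obtained from $F$ by replacing each monomial with an element $a^{i_1}_{(-1)}\cdots a^{i_s}_{(-1)}1$. The word $W=W_-b_nW_+$ has
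$$p(W)=p+\operatorname{wt}F-n,\qquad q(W)=q+\max(-n,0).$$
The first formula of $(*)$ and lemma 3.5 show that $\pi(Ww)\equiv Z(uF_n)$ modulo $N(p(W)-1,q(W))$. But $b\in C_2(V)$, so the second formula shows that $\pi(Ww)$ itself lies in this space. This proves lemma 3.6.

## 4. The irreducibility theorem.

Suppose now that $V$ is self-dual and that every irreducible component of $X$ is a symplectic cone. Let $Y$ and $Y'$ be components, possibly equal.

Choose $\eta$ in the open cone of $Y'$ given by lemma 2.3, and on no other component. Use lemma 2.4 to choose $U$ inside the corresponding open cone of $Y$, and disjoint from the other components. Then any line in $X$ starting at $\eta$ lies in $Y'$, and any line or conic starting in $U$ lies in $Y$.

Let $F_n^0$ be the component of $F_n$ of bidegree $(\operatorname{wt}F-n,\max(-n,0))$. It is the sum of the terms that do not involve both a positive and a negative index. The other terms have the same $p$ and larger $q$. Let $I$ be the bihomogeneous ideal of $A$ generated by all the $F_n^0$. By lemma 3.6,
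$$Z(u)\in N(p-1,q)+N(p,q+\tfrac12)\qquad\text{for }u\in I\text{ of bidegree }(p,q).\tag{1}$$

A zero of $I$ gives two lines in $X$, with coordinates
$$\sum_{n\le0}x_{i,n}t^{\Delta_i+n}\qquad\text{and}\qquad\sum_{n\ge0}x_{i,n}t^{\Delta_i-n}.$$
The first starts in $U$, the second starts at $\eta$, and they share the coefficients $x_{i,0}$. We can think of them as a conic that has broken in two. The initial velocity of the first line has coordinates $v_i=x_{i,1-\Delta_i}$.

If $u\in A$ has bidegree $(p,q)$, and $D=\phi H_{i_1}\cdots H_{i_\sigma}$ has weight $\kappa$, then $\phi v_{i_1}\cdots v_{i_\sigma}$ has bidegree $(\sigma+2\kappa,\kappa)$. Repeated use of lemma 3.6 gives
$$DZ(u)\equiv Z(\phi v_{i_1}\cdots v_{i_\sigma}u)\pmod{N(p+\sigma+2\kappa-1,\ q+\kappa)}.\tag{2}$$

**Lemma 4.1.** *There are finitely many monomials $u_1=1,u_2,\ldots,u_s$ in the variables, of bidegrees $(p_j,q_j)$, with the following property. Put $Z_j=Z(u_j)$. Every element of $N(p,q)$ is a finite sum of terms $DZ_j$, where $D$ is a differential operator on $U$ of order at most $\sigma$ and weight $\kappa$, with*
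$$\sigma+2\kappa+p_j\le p,\qquad\kappa+q_j\ge q.$$

Proof. Consider a zero of $I$ at which all the $v_i$ vanish. The first line is constant by part 2 of lemma 2.3. In particular the $x_{i,0}$ vanish, so the second line is constant by part 3. Hence all the variables are nilpotent modulo $I$ and the $v_i$.

So finitely many monomials $u_j$ span this quotient over $O(U)$. By induction on $p-2q$, they span $A/I$ over $O(U)[v_1,\ldots,v_r]$.

Now let $u$ have bidegree $(p,q)$. Write it as a sum of terms $\phi v_{i_1}\cdots v_{i_\sigma}u_j$ and an element of $I$, all of bidegree $(p,q)$. By (1) and (2), $Z(u)$ has the required form modulo $N(p-1,q)+N(p,q+\frac12)$. This space is spanned by images of elements of bidegree $(p',q')$ with $p'\le p$, $q'\ge q$ and $0\le p'-2q'<p-2q$. Induction on $p-2q$ proves lemma 4.1.

The weight $h$ component $Z_{j,h}$ of $Z_j$ lies in $O(Y)_h$. Using the norms of lemma 2.4, put
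$$\beta_j(h)=(1+h)^{-p_j}\|Z_{j,h}\|\quad(h\ge0),\qquad\beta_j(h)=0\quad(h<0).$$

**Lemma 4.2.** *There is a constant $C$ such that $\beta_j(h)\le C^{1+h}$ for all $j$ and all $h\ge0$.*

Proof. The $H_i$ generate the vector fields on the affine symplectic variety $U$, so $E=\sum\phi_iH_i$ with $\phi_i\in O(U)_{1-\Delta_i}$. The element $\varepsilon=\sum\phi_iv_i$ has bidegree $(1,0)$. Its value at a zero of $I$ is $\pm\omega(E,\gamma'(0))$, where $\gamma$ is the first line. This vanishes by lemma 2.3, so $\varepsilon^m\in I$ for some $m$. By (1) and (2),
$$E^mZ_j\in N(p_j+m-1,\ q_j)+N(p_j+m,\ q_j+\tfrac12).$$

Use lemma 4.1 to write $E^mZ_j$ as a fixed finite sum of terms $DZ_i$, and take components of weight $h>0$. The left side becomes $h^mZ_{j,h}$, so lemma 2.4 gives
$$\beta_j(h)\le C\sum(1+h)^{\sigma+2\kappa+p_i-p_j-m}\,\beta_i(h-\kappa),$$
with one summand for each term.

For terms from the first space the exponent is at most $-1$, and $h-\kappa-q_i\le h-q_j$. For terms from the second space the exponent is at most $0$, and $h-\kappa-q_i\le h-q_j-\frac12$.

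Let $M_l$ be the maximum of the numbers $\beta_i(h)$ with $h-q_i\le l$. For large $l\in\frac12\mathbf Z$ we obtain
$$M_l\le\frac Cl\,M_l+C\,M_{l-1/2}.$$
So $M_l\le2C\,M_{l-1/2}$ for all large $l$. This proves lemma 4.2.

We can now prove the main result.

**Theorem 4.3.** *Let $V$ be a self-dual vertex algebra as in section 3, and suppose that every irreducible component of its associated variety $X$ is a symplectic cone. Then $X$ is irreducible. Moreover, for general $\eta\in X$, a general point of $X$ is the starting point of a conic that ends at $\eta$.*

Proof. We claim that some conic starts in $U$ and ends at $\eta$. Suppose not. By the Nullstellensatz the $F_n$ generate the unit ideal of $A$. They are homogeneous for the grading by $p$, so each $u_j$ is a sum of elements $uF_n$ with $u$ bihomogeneous and $uF_n$ of $p$-degree $p_j$.

By lemma 3.6, $Z_j\in N(p_j-1,q)$ for some $q$. By lemma 4.1, $Z_j$ is then a fixed finite sum of terms $DZ_i$ with
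$$\sigma+2\kappa+p_i\le p_j-1 .$$
Lemma 2.4 gives
$$\beta_j(h)\le\frac C{1+h}\max\beta_i(h-\kappa),\tag{3}$$
where the maximum is over these terms. Each of them satisfies
$$2(h-\kappa)-p_i\ge(2h-p_j)+1 .$$

Suppose that $\beta_j(h_0)\neq0$. Apply (3) repeatedly, choosing a maximal term each time. This produces weights $h_0,h_1,\ldots\ge0$ with $n/2-C\le h_n\le h_0+Cn$. By lemma 4.2,
$$\beta_j(h_0)\le\frac{C^{\,n}\,C^{\,1+h_n}}{(1+h_0)\cdots(1+h_{n-1})}.$$
The numerator grows at most exponentially in $n$ and the denominator grows faster, so the right side tends to zero.

Hence all the $Z_j$ vanish. This is impossible, because $Z_1=\pi(w)$ has a nonzero constant term. The claim follows.

The conic lies in the closed cone $Y$, so its end $\eta$ does too. As $\eta$ lies on no component other than $Y'$, we have $Y=Y'$, and $X$ is irreducible.

Finally, $U$ could have been chosen inside any given open cone. The starting points of conics ending at $\eta$ form a constructible set, which is stable under $\mathbf C^*$ because $\gamma(t)$ may be replaced by $c\cdot\gamma(t/c)$. This set meets every open cone, so it contains a dense open set. This proves theorem 4.3.

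In the two corollaries $\mathfrak g$ is a simple Lie algebra and $k\ne-h^\vee$ is any noncritical complex level, so that the vertex algebras are conformal.

**Corollary 4.4.** *If the associated variety of the simple affine vertex algebra $L_k(\mathfrak g)$ lies in the nilpotent cone, then it is the closure of one nilpotent orbit.*

Proof. The algebra is strongly generated in weight 1. It is simple and satisfies $L_1V_1=0$, so it is self-dual by Li's theorem [L94]. Its associated variety is a closed subvariety of $\mathfrak g^*\cong\mathfrak g$ stable under the adjoint group $G$, with the Kirillov-Kostant bracket. So its components are closures of nilpotent orbits.

The symplectic form on a nilpotent orbit extends to a resolution of its closure ([P], [Be]). Therefore either $X$ is a point or theorem 4.3 applies. This proves corollary 4.4.

**Corollary 4.5.** *For any nilpotent $e\in\mathfrak g$, if the simple W-algebra $W_k(\mathfrak g,e)$ is quasi-lisse then its associated variety is irreducible.*

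Proof. The associated variety does not depend on the conformal vector, so we use the one given by the Dynkin grading. The algebra is then strongly generated by finitely many elements with weights in $1+\frac12\mathbf Z_{\ge0}$ [K-W], and it is self-dual [A-E, section 6].

Its associated variety is a closed Poisson subvariety of the Slodowy slice $S_e$ ([D-K], [A15]). The leaves of $S_e$ are the connected components of its intersections with orbits $\mathbf O$, with the restricted symplectic forms [G-G].

Homogeneous invariant polynomials of positive degree are constant on leaves and have positive weight, so they vanish on any Poisson subcone with finitely many leaves. Hence each component of $X$ is a component of $\overline{\mathbf O}\cap S_e$ for some nilpotent orbit $\mathbf O$.

The map $G\times S_e\to\mathfrak g$ is smooth. So the inverse image of $S_e$ in a $G$-equivariant resolution of $\overline{\mathbf O}$ is a resolution of $\overline{\mathbf O}\cap S_e$, and the symplectic form extends to it by restriction. Again either $X$ is a point or theorem 4.3 applies. This proves corollary 4.5.

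## 5. Open problems.

**Problem 5.1.** Is every positive dimensional component of the associated variety of a quasi-lisse vertex algebra a symplectic cone? This would remove the assumption on singularities from theorem 4.3. It would be enough to prove the three statements of lemma 2.3 for these components.

**Problem 5.2.** Replace self-duality by simplicity. All that is needed is a vector $w$ as in lemma 3.2, for general $\eta$ in one component of $X$.

**Problem 5.3.** Arakawa and Moreau also conjecture that $X$ is equidimensional when $V$ is simple but not quasi-lisse. The Heisenberg algebra in example 3.3 shows that lemma 4.2 fails in this generality. Is there a substitute for it?

**Problem 5.4.** For vertex algebras coming from four dimensional superconformal theories, $X$ is expected to be the Higgs branch [B-R], which is hyperkähler. The conics in theorem 4.3 have the same degree as twistor lines. Can the hyperkähler potential be recovered from the growth of the function $\pi(w)$?

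## References.

[A12] T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras. Math. Z. 270 (2012), 559–575.

[A15] T. Arakawa, Associated varieties of modules over Kac-Moody algebras and $C_2$-cofiniteness of W-algebras. Int. Math. Res. Not. 2015, 11605–11666.

[A-E] T. Arakawa, J. van Ekeren, Rationality and fusion rules of exceptional W-algebras. J. Eur. Math. Soc. 25 (2023), 2763–2813.

[A-K] T. Arakawa, K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations. Progr. Math. 326 (2018), 41–57.

[A-M17] T. Arakawa, A. Moreau, Sheets and associated varieties of affine vertex algebras. Adv. Math. 320 (2017), 157–209.

[A-M18a] T. Arakawa, A. Moreau, Joseph ideals and lisse minimal W-algebras. J. Inst. Math. Jussieu 17 (2018), 397–417.

[A-M18b] T. Arakawa, A. Moreau, On the irreducibility of associated varieties of W-algebras. J. Algebra 500 (2018), 542–568.

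[Be] A. Beauville, Symplectic singularities. Invent. Math. 139 (2000), 541–549.

[B-R] C. Beem, L. Rastelli, Vertex operator algebras, Higgs branches, and modular differential equations. J. High Energy Phys. 2018, no. 8, 114.

[B-G] E. Bombieri, W. Gubler, Heights in Diophantine geometry. Cambridge University Press, 2006.

[B99] R. E. Borcherds, Quantum vertex algebras. Preprint math.QA/9903038.

[D-K] A. De Sole, V. Kac, Finite vs affine W-algebras. Jpn. J. Math. 1 (2006), 137–261.

[Ga] D. Gaiotto, Asymptotically free $N=2$ theories and irregular conformal blocks. Preprint arXiv:0908.0307.

[G-G] W. L. Gan, V. Ginzburg, Quantization of Slodowy slices. Int. Math. Res. Not. 2002, 243–255.

[Gi] V. Ginzburg, On primitive ideals. Selecta Math. 9 (2003), 379–407.

[J] A. Joseph, On the associated variety of a primitive ideal. J. Algebra 93 (1985), 509–523.

[K-W] V. Kac, M. Wakimoto, Quantum reduction and representation theory of superconformal algebras. Adv. Math. 185 (2004), 400–458.

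[Ke] S. Kebekus, Lines on contact manifolds. J. Reine Angew. Math. 539 (2001), 167–177.

[La] Y. Laurent, Polygône de Newton et $b$-fonctions pour les modules microdifférentiels. Ann. Sci. École Norm. Sup. 20 (1987), 391–441.

[L94] H. Li, Symmetric invariant bilinear forms on vertex operator algebras. J. Pure Appl. Algebra 96 (1994), 279–297.

[L05] H. Li, Abelianizing vertex algebras. Comm. Math. Phys. 259 (2005), 391–411.

[P] D. Panyushev, Rationality of singularities and the Gorenstein property for nilpotent orbits. Funct. Anal. Appl. 25 (1991), 225–226.

[S-Y-Z] P. Shan, W. Yan, Q. Zhao, Cyclotomic level maps and associated varieties of simple affine vertex algebras. 2025 preprint.

[Z] Y. Zhu, Modular invariance of characters of vertex operator algebras. J. Amer. Math. Soc. 9 (1996), 237–302.
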